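\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\hZ}{\widehat{\mathbb Z}}
\newcommand{\cz}{\mathcal Z}
\newcommand{\ck}{\mathcal K}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bff}{\mathbf f}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
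\newcommand{\ASL}{\mathrm{ASL}}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator*{\Mean}{Mean}

\begin{document}

\title[Affinely Invariant Processes]{Directional Factors and Affinely Invariant Processes on $\Z^2$ and $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the random subsets of $\Z^2$, and more generally the processes indexed by $\Z^2$, whose law is invariant under $\SL_2(\Z)\ltimes\Z^2$. The ergodic ones are exactly those of the form $x(n)=F(a+\theta n,\varphi(n),U_n)$, where $n\mapsto a+\theta n$ is a random profinite affine map, $\varphi$ is a Haar random polynomial with values in an inverse limit of nilmanifolds, and the $U_n$ are i.i.d. Fr\c aczyk and Machado recently obtained a classification on $\Z^d$ for $d\ge3$. Our proof works for all $d\ge2$, and allows $\SL_d(\Z)$ to be replaced by any subgroup, possibly of infinite index, that contains a transvection and is Zariski dense in $\SL_d$ or $\Sp_d$. It rests on a bound for the number of directions in which a $\Z^d$-action has exceptional Host--Kra factors. We deduce that symmetry under such a group forces symmetry under its congruence closure, and that a totally ergodic process with such a symmetry is i.i.d.
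\end{abstract}

\maketitle

\section{Introduction}

In the 1930's de Finetti showed that a sequence of random variables whose law is unchanged by all permutations of the indices is a mixture of i.i.d.\ sequences. When the group of symmetries is made smaller, new examples appear, and one would like to list them (see \cite{Ald}). For symmetries of an affine nature the new examples tend to come from polynomials and nilmanifolds. This happens for processes on $\Z$ that are invariant under translations and dilations (\cite{Jen}, \cite{Fr}), and for several kinds of exchangeability on infinite dimensional cubes (\cite{CS}, \cite{CGS}).

Fr\c aczyk and Machado \cite{FM} recently considered the group $\ASL_d(\Z)=\SL_d(\Z)\ltimes\Z^d$. For $d\ge3$ they proved that every $\ASL_d(\Z)$-invariant random subset of $\Z^d$ is obtained by drawing a random polynomial, and then keeping each site independently with a probability determined by the value of the polynomial. This is the lattice version of the problem of describing the $\ASL_d(\R)$-invariant point processes, a class that arises in the study of the Lorentz gas and of quasicrystals (\cite{MS}, \cite{RSW}). Their theorem leaves open the case of the plane. The group is very different there. For $d\ge3$ the group $\SL_d(\Z)$ has property (T), cocycle superrigidity and the congruence subgroup property, whereas $\SL_2(\Z)$ is virtually free and has none of them.

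In this paper we settle the planar case. We show that the ergodic $\ASL_2(\Z)$-invariant processes are exactly those of the form
\[
x(n)=F\bigl(a+\theta n,\ \varphi(n),\ U_n\bigr).
\]
Here $F$ is a fixed Borel function, and its three arguments come from independent sources: a Haar random element $(\theta,a)$ of $\SL_2(\hZ)\ltimes\hZ^2$, a Haar random polynomial $\varphi$ into an inverse limit of nilmanifolds, and i.i.d.\ variables $U_n$. No rigidity property of the group is used. The same proof therefore works in every dimension $d\ge2$, for every subgroup $\Gamma\subseteq\SL_d(\Z)$ that contains a transvection and is Zariski dense in $\SL_d$ or $\Sp_d$ (Theorem~\ref{main}). For $\Gamma=\SL_d(\Z)$ with $d\ge3$ this is a form of the theorem in \cite{FM}. The new cases include the plane, the symplectic groups, and subgroups of infinite index in every dimension.

The starting point is an idea from the work of Robinson, Rosenblatt and \c Sahin on directional ergodicity \cite{RRS}, with roots in Pugh and Shub \cite{PS}. A direction fails to be ergodic when the spectral measure charges the \emph{wall} perpendicular to it. Walls in different directions have small intersections, so few of them can carry much mass. (Bj\"orklund and Fish \cite{BF} use a similar count for rational directions.) We carry out this count for the Host--Kra factors of a direction, in place of its invariant functions. The count is relevant because a transvection $u$ fills $\Gamma$ with straight lines $r\mapsto\gamma u^r\gamma'$. Along such a line, all points of a finite pattern move parallel to one vector, and we are free to choose this vector to be unexceptional.

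The paper is arranged as follows. Section~\ref{s:def} contains the definitions, the statement of the classification, and some examples. In Section~\ref{s:dir} we count walls (Theorem~\ref{walls}). The fact that higher order walls have small intersections is the concatenation theorem of Tao and Ziegler \cite{TZ}. It follows that averages along generic lines in $\Gamma$ see only the Host--Kra factors of the whole $\Z^d$-action.

Section~\ref{s:nil} computes these averages on nilmanifolds. We show that all lines in a generic direction are nearly equidistributed, with one and the same distribution (Proposition~\ref{lines}). The notion of irrationality used there, and the method of examining a leading coefficient, are adapted from Green and Tao \cite{GT2}.

In Section~\ref{s:struct} we find the limit of these averages for an arbitrary ergodic stationary process, with no symmetry assumed (Theorem~\ref{limit}). An invariant process equals its own average, and the classification follows. Since each ergodic component is treated separately, we do not need the non-ergodic structure theorem \cite{JM} that is used in \cite{FM}.

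Section~\ref{s:more} gives three consequences. Invariance under $\Gamma$ implies invariance under the congruence closure of $\Gamma$ (Corollary~\ref{cong}). A totally ergodic invariant process is i.i.d.\ (Theorem~\ref{iid}). Finally, we classify the $\ASL_d(\R)$-invariant point processes, $d\ge2$, whose samples lie in affine lattices (Corollary~\ref{pp}).

\section{Definitions and examples}\label{s:def}

\subsection{Invariant processes}
Fix $d\ge2$ and a compact metric space $S$. Let $X=S^{\Z^d}$, with the shift action $(T^nx)(m)=x(m+n)$. A \emph{process} is a random element of $X$, and we identify it with its law $\mu$. Random subsets correspond to $S=\{0,1\}$. For $\Gamma\subseteq\SL_d(\Z)$, we call a process \emph{$\Gamma$-invariant} if its law is preserved by $x\mapsto x\circ A$ for every affine map $A\in\Gamma\ltimes\Z^d$. In particular, such a process is stationary. It is \emph{$\Gamma$-ergodic} if this action of $\Gamma\ltimes\Z^d$ is ergodic.

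A \emph{transvection} is a matrix $u=I+w_0\sigma_0^{\mathsf T}$, where $w_0,\sigma_0\in\Z^d$ are nonzero and $\sigma_0\cdot w_0=0$. Thus $u^r=I+rw_0\sigma_0^{\mathsf T}$.

\begin{dfn}
A subgroup $\Gamma\subseteq\SL_d(\Z)$ is \emph{admissible} if it contains a transvection, and its Zariski closure is either $\SL_d$ or the group $\Sp_d$ of a nondegenerate alternating form.
\end{dfn}

A subgroup of $\SL_2(\Z)$ is admissible exactly when it contains a nontrivial unipotent element and is not virtually cyclic. This includes all subgroups of finite index, and also groups of infinite index such as the one generated by $\left(\begin{smallmatrix}1&3\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\3&1\end{smallmatrix}\right)$. We write $\hZ=\varprojlim\Z/q\Z$, and $\overline\Gamma$ for the closure of $\Gamma$ in $\SL_d(\hZ)$.

\subsection{Haar polynomials}
We refer to \cite{CG} for standard facts about nilpotent Lie groups. Let $G$ be a connected, simply connected nilpotent Lie group with Lie algebra $\fg$, and let $\Lambda\subseteq G$ be a lattice. The word \emph{rational} refers to the $\Q$-span of $\log\Lambda$. The set $\log\Lambda$ contains an additive lattice of $\fg$. A \emph{filtration} is a chain of rational subspaces
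\[
\fg=\fg_1\supseteq\fg_2\supseteq\dots\supseteq\fg_{s+1}=\{0\},\qquad[\fg_a,\fg_b]\subseteq\fg_{a+b},
\]
and $G/\Lambda$ together with a filtration is a \emph{filtered nilmanifold}.

For $e\ge1$, let $\fp$ be the space of polynomial maps $Z:\R^e\to\fg$ whose homogeneous part $Z_l$ of degree $l$ takes values in $\fg_l$ for every $l\ge1$. Let $\fp_0$ consist of those with $Z(0)=0$. Both are nilpotent Lie algebras under the pointwise bracket, so $\exp\fp$ and $\exp\fp_0$ are groups of $G$-valued maps. The elements of $\exp\fp$ that send $\Z^e$ into $\Lambda$ form a discrete subgroup. It contains the exponentials of a basis of $\fp$, so it is cocompact.

\begin{dfn}
Choose $\exp Z$ according to normalized Haar measure on a fundamental domain for this subgroup. The random map $\varphi:\Z^e\to G/\Lambda$ given by $\varphi(n)=\exp Z(n)\Lambda$ is the \emph{Haar polynomial}.
\end{dfn}

The law of $\varphi$ is preserved by left multiplication by elements of $G$, and by precomposition with elements of $\GL_e(\Z)\ltimes\Z^e$. Its finite dimensional distributions are as follows. For a finite set $P\subseteq\Z^e$, let $V_l\subseteq\R^P$ be the space of restrictions to $P$ of real polynomials of degree at most $l$. Restriction to $P$ maps $\fp$ onto the rational subalgebra
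\begin{equation}\label{e:leib}
\fm=\sum_{l\ge1}\fg_l\otimes V_l\subseteq\fg^P.
\end{equation}
Hence the law of $\varphi|_P$ is Haar measure on the nilmanifold $M/(M\cap\Lambda^P)\subseteq(G/\Lambda)^P$, where $M=\exp\fm$. Groups of this kind were studied by Leibman \cite{L2}.

A \emph{pro-nilmanifold} $N$ is an inverse limit of filtered nilmanifolds $G^{(k)}/\Lambda^{(k)}$, under homomorphisms $G^{(k+1)}\to G^{(k)}$ that map $\Lambda^{(k+1)}$ into $\Lambda^{(k)}$ and each $\fg_l^{(k+1)}$ onto $\fg_l^{(k)}$. These maps carry Haar polynomials to Haar polynomials, so there is a Haar polynomial $\varphi:\Z^e\to N$.

\subsection{Polynomial processes}

\begin{dfn}\label{d:poly}
Let $N$ be a pro-nilmanifold and let $F:\hZ^d\times N\times[0,1]\to S$ be Borel. Let $a\in\hZ^d$ and $\theta\in\overline\Gamma$ be Haar random, let $\varphi:\Z^d\to N$ be the Haar polynomial, and let $U_n$, $n\in\Z^d$, be uniform on $[0,1]$, with all of these independent. We call
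\begin{equation}\label{e:model}
x(n)=F\bigl(a+\theta n,\varphi(n),U_n\bigr)
\end{equation}
a \emph{polynomial process} for $\Gamma$.
\end{dfn}

A polynomial process is $\Gamma$-invariant. Indeed, the substitution $n\mapsto\gamma n+t$ replaces $(a,\theta)$ by $(a+\theta t,\theta\gamma)$, and it preserves the laws of $\varphi$ and $(U_n)$. Our main result is the converse.

\begin{thm}\label{main}
Let $d\ge2$ and let $\Gamma\subseteq\SL_d(\Z)$ be admissible. A process is $\Gamma$-invariant and $\Gamma$-ergodic if and only if it is a polynomial process for $\Gamma$. Every $\Gamma$-invariant process is a mixture of polynomial processes.
\end{thm}

\begin{example}
If $F$ depends only on its last argument, the process is i.i.d. If it depends only on the first, we get periodic sets in random position and their limits. For instance, the indicator function of $\hZ^d\setminus\bigcup_{p\text{ prime}}p\hZ^d$ gives the stationary version of the set of visible lattice points.
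\end{example}

\begin{example}
Let $N=\T=\R/\Z$ with $\fg_1=\dots=\fg_s=\R$. Then $\varphi$ is a polynomial of degree at most $s$ with independent uniform coefficients. For an arc $J\subseteq\T$ we obtain the random set $\{n:\varphi(n)\in J\}$, which for $s=1$ is a cut-and-project set. The Heisenberg nilmanifold gives sets defined in a similar way by bracket polynomials.
\end{example}

\begin{example}
Some hypothesis on $\Gamma$ is needed. By \eqref{e:leib}, the values $\varphi(0)$ and $\varphi(n)$ are independent for $n\ne0$. So in a polynomial process, the spectral measure of a function of $x(0)$ is a multiple of Lebesgue measure plus atoms at rational points of $\T^d$. Now let $\Gamma\subseteq\SL_2(\Z)$ be infinite cyclic. Its transpose preserves a non-atomic singular probability measure on $\T^2$. If $\alpha$ has this law and $\beta\in\T$ is uniform and independent, then $x(n)=\alpha\cdot n+\beta$ is $\Gamma$-invariant, but it is not a mixture of polynomial processes.
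\end{example}

\section{Directional factors of $\Z^d$-actions}\label{s:dir}

In this section $T$ is any measure preserving $\Z^d$-action on a Lebesgue probability space $(X,\mu)$. Functions are real valued, and $T^nf=f\circ T^n$. We write $\Mean$ for the limit of averages over large boxes in a subgroup or a coset.

\subsection{Seminorms and factors}
We recall some facts from \cite{HK}, \cite{Ho}, \cite{CZ} and \cite{TZ}. For subgroups $H_1,\dots,H_l\subseteq\Z^d$ and bounded $f$, the formula
\[
\|f\|_{H_1,\dots,H_l}^{2^l}=\Mean_{h\in H_1\times\dots\times H_l}\int\prod_{\omega\in\{0,1\}^l}T^{\omega_1h_1+\dots+\omega_lh_l}f\,d\mu
\]
defines a $T$-invariant seminorm, which is at most $\|f\|_{L^{2^l}}$. The mean may also be taken one variable at a time. If different functions $f_\omega$ are placed at the vertices, the absolute value of the mean is at most the product of their seminorms. This is the Gowers--Cauchy--Schwarz inequality.

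Suppose $l\ge2$. The mean over $h_2,\dots,h_l$ equals $\|f\cdot T^{h_1}f\|_{H_2,\dots,H_l}^{2^{l-1}}$, which is nonnegative, and likewise for the other variables. So if each $H_t$ has finite index in $H_t'$, then
\begin{equation}\label{e:index}
\|f\|_{H_1,\dots,H_l}^{2^l}\le\Bigl(\prod_{t}[H_t':H_t]\Bigr)\|f\|_{H_1',\dots,H_l'}^{2^l}.
\end{equation}

When all $H_t$ equal $H$ we write $\|f\|_{H;l}$. There is a $T$-invariant $\sigma$-algebra $\cz_H^l$, increasing with $l$, such that $\|f\|_{H;l}=0$ if and only if $\E(f|\cz_H^l)=0$. Consequently
\begin{equation}\label{e:l2}
\|f\|_{H;l}^{2^l}\le\|\E(f|\cz_H^l)\|_2^2\qquad\text{when }|f|\le1.
\end{equation}
We put $\cz=\bigvee_l\cz^l_{\Z^d}$, and we call $\cz^l_{\Z w}$ a \emph{directional factor}. We will use the following two results.

\begin{thm}[Host {\cite[Proposition 1]{Ho}}]\label{host}
If $v_1,\dots,v_m\in\Z^d$ and $|f_1|,\dots,|f_m|\le1$, then
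\[
\limsup_{R\to\infty}\Bigl\|\frac1R\sum_{r=1}^R\prod_{t=1}^mT^{rv_t}f_t\Bigr\|_2\le\|f_1\|_{\Z v_1,\Z(v_2-v_1),\dots,\Z(v_m-v_1)}.
\]
\end{thm}

\begin{thm}[Tao and Ziegler {\cite[Theorem 1.15]{TZ}}]\label{concat}
For subgroups $H,H'\subseteq\Z^d$ and $l,l'\ge1$, one has $\cz_H^l\cap\cz_{H'}^{l'}\subseteq\cz_{H+H'}^{l+l'-1}$ modulo null sets.
\end{thm}

\subsection{Counting walls}
The factor $\cz^1_{\Z w}$ consists of the $T^w$-invariant sets. Thus $\|\E(f|\cz^1_{\Z w})\|_2^2$ is the mass that the spectral measure of $f$ gives to the wall $\{t\in\T^d:w\cdot t=0\}$. Any $d$ independent walls meet in a finite set of rational points. If $f$ has no spectral mass at rational points, then the masses of a family of walls in general position add up to at most $(d-1)\|f\|_2^2$. This is the kind of count made in \cite[Section 5]{RRS}. Here is its analogue for all $l$, which is a variant of the Bessel inequality in \cite{TZ}.

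\begin{thm}\label{walls}
Let $w_1,w_2,\ldots\in\Z^d$ be vectors, any $d$ of which are linearly independent. If $\E(f|\cz)=0$, then for every $l\ge1$,
\[
\sum_{i}\|\E(f|\cz^l_{\Z w_i})\|_2^2\le(d-1)\|f\|_2^2.
\]
\end{thm}

\begin{proof}
We first check that the projections $\Pi_i=\E(\,\cdot\,|\cz^l_{\Z w_i})$ commute. Let $\mathcal Y$ be a $T$-invariant $\sigma$-algebra, let $\phi$ be bounded with $\|\phi\|_{H;l}=0$, and put $\phi'=\E(\phi|\mathcal Y)$. In the formula for $\|\phi'\|_{H;l}$ we may replace $\phi'$ by $\phi$ at the vertex $\omega=0$, since the other factors are $\mathcal Y$-measurable. The Gowers--Cauchy--Schwarz inequality gives $\|\phi'\|_{H;l}=0$. So the orthogonal projection $\E(\,\cdot\,|\mathcal Y)$ preserves $L^2(\cz_H^l)^\perp$, and hence commutes with $\E(\,\cdot\,|\cz^l_H)$.

A product of $d$ of the $\Pi_i$, with distinct indices, is therefore the projection onto the intersection of their ranges. By Theorem~\ref{concat} this intersection lies in $L^2(\cz_H^{dl})$ for a subgroup $H$ of finite index in $\Z^d$. By \eqref{e:index} we have $\cz_H^{dl}\subseteq\cz^{dl}_{\Z^d}$. So every such product annihilates $f$.

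For $I\subseteq\{1,\dots,n\}$ put $f_I=\prod_{i\in I}\Pi_i\prod_{i\le n,\,i\notin I}(1-\Pi_i)f$. These functions are orthogonal, their sum is $f$, and $f_I=0$ when $|I|\ge d$. Thus
\[
\sum_{i\le n}\|\Pi_if\|_2^2=\sum_I|I|\,\|f_I\|_2^2\le(d-1)\|f\|_2^2.\qedhere
\]
\end{proof}

\subsection{Generic lines in $\Gamma\ltimes\Z^d$}
From now on $\Gamma$ is admissible, and $u=I+w_0\sigma_0^{\mathsf T}\in\Gamma$ is a transvection. Call a sequence in $\Z^e$ \emph{generic} if every nonzero polynomial with rational coefficients vanishes at only finitely many of its terms.

\begin{lem}\label{generic}
There are $\gamma_j\in\Gamma$ with $\gamma_j\equiv I\pmod{j!}$, and integers $c_j$, with the following properties. The sequence $w_j=\gamma_jw_0$, $j\ge1$, is generic, and any $d$ of its terms are linearly independent. The sequence $(\sigma_j,c_j)$, where $\sigma_j=\gamma_j^{\mathsf T}\sigma_0$, is generic in $\Z^{d+1}$.
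\end{lem}

\begin{proof}
The Zariski closure $\mathbf G$ of $\Gamma$ is an irreducible variety, and both $\mathbf G$ and its transpose act transitively on nonzero vectors. So for a nonzero polynomial $D$, the function $\gamma\mapsto D(\gamma w_0)D(\gamma^{\mathsf T}\sigma_0)$ is not identically zero on $\mathbf G$. Neither is it on any finite index subgroup of $\Gamma$, since such a subgroup is still Zariski dense.

Enumerate the nonzero rational polynomials on $\Q^d$. At step $j$, let $D$ be the product of the first $j$ of them and of finitely many nonzero linear forms, chosen so that $D$ vanishes on every subspace spanned by at most $d-1$ of $w_1,\dots,w_{j-1}$. Choose $\gamma_j\equiv I\pmod{j!}$ with $D(w_j)D(\sigma_j)\ne0$.

Finally, enumerate the nonzero rational polynomials $D_1,D_2,\dots$ on $\Q^{d+1}$. Choose $c_j$ so that $D_t(\sigma_j,c_j)\ne0$ for each $t\le j$ for which $D_t(\sigma_j,\cdot)$ is not identically zero. For fixed $t$ this applies to all large $j$.
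\end{proof}

We fix these sequences. For $i\ge j$ and $r\in\Z$, define
\begin{equation}\label{e:A}
A_{i,j,r}(p)=\gamma_i\gamma_jp+j!\,r\,(\sigma_j\cdot p+c_j)\,w_i.
\end{equation}
The linear part of this map is $\gamma_iu^{j!r}\gamma_j$, so $A_{i,j,r}\in\Gamma\ltimes\Z^d$. Also $A_{i,j,r}(p)\equiv p\pmod{j!}$. For a bounded function $C$ on $\Gamma\ltimes\Z^d$, we write $\Lim C(A)=c$ if
\[
\limsup_{j\to\infty}\ \limsup_{i\to\infty}\ \limsup_{R\to\infty}\ \Bigl|\frac1R\sum_{r=1}^RC(A_{i,j,r})-c\Bigr|=0.
\]
Suppose $C$ is uniformly bounded and depends measurably on a point of a probability space, and that $\Lim C(A)$ exists almost everywhere. Then the limit is measurable, and by Fatou's lemma $\Lim$ commutes with integration.

\begin{cor}\label{char}
Let $P\subseteq\Z^d$ be finite, and let $f_p$, $p\in P$, be bounded functions. Then
\[
\Lim\Bigl(\int\prod_{p\in P}T^{Ap}f_p\,d\mu-\int\prod_{p\in P}T^{Ap}\E(f_p|\cz)\,d\mu\Bigr)=0.
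\]
\end{cor}

\begin{proof}
We may assume $m=|P|\ge2$. By telescoping and scaling, it is enough to show that $\Lim\int\prod_pT^{Ap}f_p\,d\mu=0$ when all $|f_p|\le1$ and $\E(f_{p_0}|\cz)=0$ for some $p_0$. For large $j$ the integers $j!(\sigma_j\cdot p+c_j)$, $p\in P$, are distinct and nonzero. Apply Theorem~\ref{host} to the functions $T^{\gamma_i\gamma_jp}f_p$, and then use \eqref{e:index}. This gives
\[
\limsup_{R\to\infty}\Bigl|\frac1R\sum_{r=1}^R\int\prod_pT^{A_{i,j,r}p}f_p\,d\mu\Bigr|\le C_j\|f_{p_0}\|_{\Z w_i;m},
\]
where $C_j$ does not depend on $i$. The right side tends to $0$ as $i\to\infty$, by \eqref{e:l2} and Theorem~\ref{walls}.
\end{proof}

\section{Directional equidistribution on nilmanifolds}\label{s:nil}

\subsection{Irrational polynomials}
For a filtered nilmanifold, put
\[
\fg_l^\nabla=\fg_{l+1}+\sum_{a+b=l,\ a,b\ge1}[\fg_a,\fg_b]\subseteq\fg_l.
\]
The next definition is a qualitative version, in several variables, of one in \cite{GT2}.

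\begin{dfn}
A polynomial $Y\in\fp_0$ on $\R^d$ is \emph{irrational} if, for every $l\ge1$ and every nonzero rational linear functional $\xi$ on $\fg_l$ that vanishes on $\fg_l^\nabla$, the form $\xi\circ Y_l$ has an irrational coefficient. A map $g$ from $\Z^d$ to a pro-nilmanifold is \emph{irrational} if at each level it has the form $n\mapsto\exp Y(n)\Lambda$ with $Y$ irrational.
\end{dfn}

Along our lines, an irrational map imitates the Haar polynomial. For Theorem~\ref{main} we need only the case $h=I$ of the next statement. The general case is used in Section~\ref{s:more}.

\begin{prop}\label{lines}
Let $g:\Z^d\to N$ be irrational, let $P\subseteq\Z^e$ be finite, and let $\varphi:\Z^e\to N$ be the Haar polynomial. Let $\Theta$ be a continuous function on $(\hZ^d\times N)^P$, and let $\epsilon>0$. Then for all $d\times e$ integer matrices $h$ outside a set of density zero, the quantity
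\[
\sup_{y\in\Z^d}\Bigl|\frac1R\sum_{r=1}^R\Theta\Bigl(\bigl(y+A_{i,j,r}hp,\ g(y+A_{i,j,r}hp)\bigr)_{p\in P}\Bigr)-\E\,\Theta\Bigl(\bigl(y+hp,\ \varphi(p)\bigr)_{p\in P}\Bigr)\Bigr|
\]
has $\limsup_j\limsup_i\limsup_R$ at most $\epsilon$. If $e=d$, this holds for $h=I$.
\end{prop}

The proof uses the following form of \cite[Theorem 2.9]{GT1}. One passes from Lipschitz to continuous functions by uniform approximation.

\begin{thm}[Green and Tao]\label{gt}
Let $M/\Lambda_M$ be a filtered nilmanifold with filtration $(\fm_l)$, let $\Theta$ be a continuous function on it, and let $\epsilon>0$. There are a constant $C$ and a finite set $\mathcal H$ of nonzero rational linear functionals on $\fm$, vanishing on $[\fm,\fm]$, with the following property. Let $W(r)=\sum_lr^lW_l$, where $W_0\in\fm$ and $W_l\in\fm_l$ for $l\ge1$, and suppose that
\[
\Bigl|\frac1R\sum_{r=1}^R\Theta(\exp W(r)\Lambda_M)-\int\Theta\Bigr|>\epsilon.
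\]
Then for some $\eta\in\mathcal H$, the coefficients of $\eta(W(r))=\sum_l\alpha_l\binom rl$ satisfy $\operatorname{dist}(\alpha_l,\Z)\le CR^{-l}$ for all $l\ge1$.
\end{thm}

\begin{lem}\label{oneline}
Let $Y$ be irrational for $G/\Lambda$, let $P\subseteq\Z^e$ be finite, let $\Theta$ be continuous on $(G/\Lambda)^P$, and let $\epsilon>0$. There is a nonzero rational polynomial $D$ on $\Z^d\times\Z^e\times\Z$ such that, whenever $D(w,\tau,c)\ne0$ and $q\in\N$,
\[
\limsup_{R\to\infty}\ \sup_B\ \Bigl|\frac1R\sum_{r=1}^R\Theta\Bigl(\bigl(\exp Y(Bp+qr(\tau\cdot p+c)w)\Lambda\bigr)_{p\in P}\Bigr)-\E\,\Theta(\varphi|_P)\Bigr|\le\epsilon.
\]
Here the supremum is over all affine maps $B:\Z^e\to\Z^d$.
\end{lem}

\begin{proof}
Give the algebra $\fm$ of \eqref{e:leib} the filtration $\fm_l=\sum_{k\ge l}\fg_k\otimes V_k$. Recall that $\E\,\Theta(\varphi|_P)$ is the integral of $\Theta$ over $M/(M\cap\Lambda^P)$. Let $\mathcal H$ and $C$ be given by Theorem~\ref{gt}.

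Write $\beta(p)=\tau\cdot p+c$, viewed as an element of $V_1$. The vector
\[
W^k(r)=\bigl(Y_k(Bp+qr\beta(p)w)\bigr)_{p\in P}
\]
lies in $\fg_k\otimes V_k$. It is a polynomial in $r$ of degree at most $k$, and its coefficient of $r^k$ is $q^kY_k(w)\otimes\beta^k$. So $W=\sum_kW^k$ has the form required in Theorem~\ref{gt}.

Fix $\eta\in\mathcal H$, and let $l$ be the largest index such that $\eta$ is nonzero on $\fg_l\otimes V_l$. Then $\eta(W(r))$ has degree at most $l$, and
\[
\alpha_l=l!\,q^l\,L_\eta(w,\tau,c),\qquad\text{where}\quad L_\eta(w,\tau,c)=\eta\bigl(Y_l(w)\otimes\beta^l\bigr).
\]
Note that $\alpha_l$ does not depend on $B$.

We claim that the real polynomial $L_\eta$ has an irrational coefficient. The $l$th powers of rational affine functions span $V_l$. So for some rational $\beta$, the rational functional $\xi(v)=\eta(v\otimes\beta^l)$ is nonzero on $\fg_l$. It vanishes on $\fg_{l+1}$, because $\beta^l\in V_{l+1}$ and $l$ is maximal. It also vanishes on $[\fg_a,\fg_b]$ when $a+b=l$, because
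\[
[v,v']\otimes\beta^l=[v\otimes\beta^a,v'\otimes\beta^b]\in[\fm,\fm]\qquad(v\in\fg_a,\ v'\in\fg_b).
\]
Since $Y$ is irrational, $\xi\circ Y_l$ has an irrational coefficient. This form is obtained from $L_\eta$ by giving $(\tau,c)$ rational values, so the claim follows.

Choose a $\Q$-linear map $\R\to\Q$ that vanishes on $\Q$ but not on some coefficient of $L_\eta$. Applying it to all the coefficients gives a nonzero rational polynomial $D_\eta$, and $L_\eta$ is irrational at each integer point where $D_\eta\ne0$. Let $D=\prod_{\eta\in\mathcal H}D_\eta$. If $D(w,\tau,c)\ne0$, then for each $\eta\in\mathcal H$ the number $\alpha_l$ above is irrational and independent of $B$. Hence $\operatorname{dist}(\alpha_l,\Z)>CR^{-l}$ for all large $R$, uniformly in $B$, and Theorem~\ref{gt} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~{\rm\ref{lines}}]
By uniform approximation we may assume that $\Theta$ factors through $((\Z/q_0\Z)^d\times G/\Lambda)^P$, for some $q_0$ and some level $G/\Lambda$ of $N$. Fixing the residues gives finitely many functions on $(G/\Lambda)^P$. Let $D$ be the product of the polynomials that Lemma~\ref{oneline} assigns to them.

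For $i\ge j\ge q_0$ the point
\[
y+A_{i,j,r}hp=(y+\gamma_i\gamma_jhp)+j!\,r\bigl((h^{\mathsf T}\sigma_j)\cdot p+c_j\bigr)w_i
\]
is congruent to $y+hp$ modulo $q_0$. So the $\limsup$ in $R$ is at most $\epsilon$ as soon as $D(w_i,h^{\mathsf T}\sigma_j,c_j)\ne0$.

Suppose that $D(w,h^{\mathsf T}\sigma,c)$ is a nonzero polynomial in $(w,\sigma,c)$. By Lemma~\ref{generic}, for all large $j$ the polynomial $D(\,\cdot\,,h^{\mathsf T}\sigma_j,c_j)$ is nonzero, and it then vanishes at only finitely many $w_i$. This proves the estimate for such $h$, and in particular for $h=I$. For any other $h$, the first row $\tau$ of $h$ satisfies $D(\,\cdot\,,\tau,\,\cdot\,)\equiv0$. Such matrices lie in a proper algebraic set, which has density zero.
\end{proof}

\subsection{Factoring countably many nilsequences}
A \emph{nilsequence} on $\Z^d$ is a function $\psi(n)=\Phi(b_1^{n_1}\cdots b_d^{n_d}\Delta)$. Here $\Delta$ is a lattice in a connected, simply connected nilpotent Lie group $L$, the $b_t$ lie in $L$, and $\Phi$ is continuous on $L/\Delta$. The factorization of a single nilsequence into irrational and periodic parts is familiar from \cite{GT2}. We need to factor infinitely many in a compatible way.

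\begin{prop}\label{factor}
Let $\psi_1,\psi_2,\ldots:\Z^d\to[0,1]$ be nilsequences. There are a pro-nilmanifold $N$, an irrational map $g:\Z^d\to N$ and a continuous map $\Psi:\hZ^d\times N\to[0,1]^\N$ such that $(\psi_k(n))_k=\Psi(n,g(n))$ for all $n\in\Z^d$.
\end{prop}

\begin{proof}
Let $L^{(k)}/\Delta^{(k)}$ be the product of the nilmanifolds of $\psi_1,\dots,\psi_k$, with Lie algebra $\fl^{(k)}$. Let $\pi$ denote the projection from level $k+1$ to level $k$. We can write
\[
\psi_k(n)=\Phi_k\bigl(\exp Z^{(k)}(n)\Delta^{(k)}\bigr),\qquad\pi Z^{(k+1)}=Z^{(k)},\qquad0\le\Phi_k\le1.
\]
By the Baker--Campbell--Hausdorff formula, $Z^{(k)}$ belongs to the space $\fp_0$ for the lower central series of $\fl^{(k)}$.

We will construct a rational subalgebra $\fg^{(k)}\subseteq\fl^{(k)}$ with a filtration, an irrational polynomial $Y^{(k)}$ for this filtration, and a polynomial $Q^{(k)}:\R^d\to\fl^{(k)}$ with rational coefficients, such that
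\begin{equation}\label{e:fact}
\exp Z^{(k)}=\exp Y^{(k)}\exp Q^{(k)},\qquad\pi\fg_l^{(k+1)}=\fg_l^{(k)},\qquad\pi Y^{(k+1)}=Y^{(k)}.
\end{equation}
Level $0$ is trivial. Given level $k$, consider all triples $((\fg_l),Y,Q)$ at level $k+1$, with $Y\in\fp_0$, that have the required properties except possibly irrationality. One such triple consists of the product of $(\fg_l^{(k)})$ with the lower central series of the new factor, the polynomial $Y^{(k)}$ extended by the last component of $Z^{(k+1)}$, and $(Q^{(k)},0)$. Choose a triple that minimizes $\sum_l\dim\fg_l$.

Suppose $Y$ is not irrational. Then there is a nonzero rational functional $\xi$ on some $\fg_l$, vanishing on $\fg_l^\nabla$, such that $\rho=\xi\circ Y_l$ has rational coefficients. If $\xi$ vanished on $\fg_l\cap\ker\pi$, it would descend to $\fg_l^{(k)}$ and contradict the irrationality of $Y^{(k)}$. So there is a rational vector $v\in\fg_l\cap\ker\pi$ with $\xi(v)=1$.

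Replace $\fg_l$ by $\ker\xi$, and leave the other terms alone. The result is a filtration of a rational subalgebra, because $\ker\xi\supseteq\fg_l^\nabla$. It has the same image under $\pi$, because $\pi v=0$. Define $Y'$ and $Q'$ by
\[
\exp Y'=\exp Y\exp(-\rho v),\qquad\exp Q'=\exp(\rho v)\exp Q.
\]
Then $Q'$ is rational, $\pi Y'=\pi Y$, and $Y'$ lies in the old space $\fp_0$. Since $Y(0)=0$, the bracket terms in the Baker--Campbell--Hausdorff formula contribute only in degrees greater than $l$. So $Y'_l=Y_l-\rho v$, which takes values in $\ker\xi$. This contradicts minimality, and the induction is complete.

The map $n\mapsto\exp Q^{(k)}(n)\Delta^{(k)}$ is periodic. Indeed, $\log\bigl(\exp(-Q^{(k)}(n))\exp Q^{(k)}(n+m)\bigr)$ is a rational polynomial in $(n,m)$ that vanishes at $m=0$. It therefore takes values in $\log\Delta^{(k)}$ for $n\in\Z^d$ and $m\in q\Z^d$, when $q$ is sufficiently divisible. The stabilizer of each of the finitely many points $\exp Q^{(k)}(n)\Delta^{(k)}$ is a rational conjugate of $\Delta^{(k)}$, and so is commensurable with $\Delta^{(k)}$.

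Let $\Lambda^{(k)}$ consist of the elements of $G^{(k)}=\exp\fg^{(k)}$ that fix all these points. This is a lattice in $G^{(k)}$, and it induces the rational structure we have been using. By \eqref{e:fact} we have $\pi Q^{(k+1)}=Q^{(k)}$, so $\pi\Lambda^{(k+1)}\subseteq\Lambda^{(k)}$. Now put
\[
N=\varprojlim G^{(k)}/\Lambda^{(k)},\qquad g(n)=\bigl(\exp Y^{(k)}(n)\Lambda^{(k)}\bigr)_k,
\]
and let the $k$th coordinate of $\Psi$ be $(n,b\Lambda^{(k)})\mapsto\Phi_k\bigl(b\exp Q^{(k)}(n)\Delta^{(k)}\bigr)$. This is well defined, and since it is periodic in $n$ it extends continuously to $\hZ^d\times N$.
\end{proof}

\section{The structure of invariant processes}\label{s:struct}

\subsection{Averaging a stationary process}
We return to the shift on $X=S^{\Z^d}$. In the next theorem $\mu$ is not assumed to be $\Gamma$-invariant.

\begin{thm}\label{limit}
Let $\mu$ be an ergodic $T$-invariant probability measure on $X$. There are a pro-nilmanifold $N$ and a Borel map $F:\hZ^d\times N\times[0,1]\to S$ such that, for every continuous function $\Theta$ on $X$,
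\[
\Lim\int\Theta(x\circ A)\,d\mu(x)=\E\,\Theta\Bigl(\bigl(F(a+n,\varphi(n),U_n)\bigr)_{n\in\Z^d}\Bigr).
\]
Here $a$, $\varphi$ and $U_n$ are as in Definition~{\rm\ref{d:poly}}.
\end{thm}

We use the structure theorem of Host and Kra \cite{HK} (see also Ziegler \cite{Zi}), as extended to $\Z^d$ by Griesmer \cite{Gr}. It states that for an ergodic $\Z^d$-action, each factor $\cz^l_{\Z^d}$ is an inverse limit of actions by translations on nilmanifolds. The Lie groups involved need not be connected. However, each of these nilmanifolds embeds, together with its translations, in one whose group is connected and simply connected \cite[1.11]{L1}. So a continuous function evaluated along an orbit is a nilsequence in our sense.

\begin{lem}\label{model}
Let $\mu$ be ergodic for $T$. There are a map $\bff:X\to[0,1]^\N$ that generates $\cz$, and $N$, $g$, $\Psi$ as in Proposition~{\rm\ref{factor}}, such that
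\begin{equation}\label{e:corr}
\int\prod_{t=1}^m\kappa_t\bigl(\bff(T^{n_t}x)\bigr)\,d\mu=\Mean_{y\in\Z^d}\prod_{t=1}^m\kappa_t\bigl(\Psi(y+n_t,g(y+n_t))\bigr)
\end{equation}
for all $n_1,\dots,n_m\in\Z^d$ and all continuous functions $\kappa_1,\dots,\kappa_m$ on $[0,1]^\N$.
\end{lem}

\begin{proof}
By the structure theorem, $\cz$ is generated by functions $f_1,f_2,\ldots:X\to[0,1]$, each of which is a continuous function on a nilmanifold factor. Let $\bff=(f_k)_k$. For almost every $x_0$, all the sequences $\psi_k(n)=f_k(T^nx_0)$ are nilsequences. By the pointwise ergodic theorem and separability, for almost every $x_0$ the left side of \eqref{e:corr} always equals $\Mean_y\prod_t\kappa_t(\bff(T^{y+n_t}x_0))$. Fix a point $x_0$ with both properties and apply Proposition~\ref{factor}.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{limit}}]
Let $P\subseteq\Z^d$ be finite, and let $\kappa_p$, $p\in P$, be continuous. Apply \eqref{e:corr} at the points $A_{i,j,r}p$ and average over $r\le R$. The estimate in Proposition~\ref{lines}, with $h=I$, is uniform in $y$, and $\Z^d$ is equidistributed in $\hZ^d$. Hence
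\begin{equation}\label{e:nillim}
\Lim\int\prod_{p\in P}\kappa_p\bigl(\bff(T^{Ap}x)\bigr)\,d\mu=\E\prod_{p\in P}\kappa_p\bigl(\Psi(a+p,\varphi(p))\bigr).
\end{equation}
Taking $P$ to be a single point shows that each $\Psi(a+p,\varphi(p))$ has the same law $\lambda$ as $\bff$. Approximation in $L^1(\lambda)$ then extends \eqref{e:nillim} to bounded Borel functions $\kappa_p$.

Choose a Borel map $K:[0,1]^\N\times[0,1]\to S$ such that, for uniform $U$, the law of $K(t,U)$ is the conditional law of $x(0)$ given $\bff=t$. Put $F(a,z,s)=K(\Psi(a,z),s)$.

By the Stone--Weierstrass theorem we may assume that $\Theta(x)=\prod_{p\in P}\chi_p(x(p))$, with each $\chi_p$ continuous on $S$. Then $\Theta(x\circ A)=\prod_pf_p(T^{Ap}x)$, where $f_p(x)=\chi_p(x(0))$. We have $\E(f_p|\cz)=\kappa_p\circ\bff$, where $\kappa_p(t)=\int_0^1\chi_p(K(t,s))\,ds$. Corollary~\ref{char} and \eqref{e:nillim} give
\[
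\Lim\int\Theta(x\circ A)\,d\mu=\E\prod_{p\in P}\kappa_p\bigl(\Psi(a+p,\varphi(p))\bigr)=\E\prod_{p\in P}\chi_p\bigl(F(a+p,\varphi(p),U_p)\bigr).\qedhere
\]
\end{proof}

\subsection{The classification}

\begin{prop}\label{ergodic}
Every polynomial process for $\Gamma$ is $\Gamma$-ergodic.
\end{prop}

\begin{proof}
First consider the process $\zeta(n)=(a+\theta n,\varphi(n))$, with values in $\hZ^d\times N$. Let $\rho$ be a bounded function of $\zeta$ that is invariant under $\Gamma\ltimes\Z^d$. Let $\Theta(\zeta)$ be a continuous function of finitely many coordinates of $\zeta$ that involves only one level $G/\Lambda$ of $N$.

At this level $\varphi(n)=b\exp Y(n)\Lambda$, where $b\in G$, and $Y\in\fp_0$ has an absolutely continuous law. For each of the countably many pairs $(l,\xi)$, the set of $Y$ for which $\xi\circ Y_l$ is rational is a null set. So $Y$ is almost surely irrational. We apply Proposition~\ref{lines} to each sample, with $h=I$ and $y=0$, absorbing $a$, $\theta$ and $b$ into the test function. Since the law of a Haar polynomial is invariant under left multiplication by $b$, we get
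\[
\Lim\Theta(\zeta\circ A)=\E\bigl(\Theta(\zeta)\,\big|\,a,\theta\bigr)\quad\text{almost surely.}
\]
Now $\E[\rho\,\Theta(\zeta\circ A)]$ does not depend on $A$. Therefore
\[
\E[\rho\,\Theta]=\E\bigl[\E(\rho|a,\theta)\,\E(\Theta|a,\theta)\bigr].
\]
The function $\E(\rho|a,\theta)$ on the compact group $\overline\Gamma\ltimes\hZ^d$ is invariant under a dense subgroup, so it is constant. Thus $\E[\rho\,\Theta]=\E\rho\cdot\E\Theta$ for all $\Theta$, and $\rho$ is constant.

The shift on $(U_n)$ is mixing, so a $\Z^d$-invariant function of $(\zeta,(U_n))$ depends only on $\zeta$. Hence the joint process is $\Gamma$-ergodic, and so is its factor \eqref{e:model}.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{main}}]
One implication is Proposition~\ref{ergodic}. For the rest, let $\mu$ be $\Gamma$-invariant, and let $\mu=\int\mu_\omega\,d\omega$ be its ergodic decomposition under $T$. Theorem~\ref{limit} assigns a pair $(N_\omega,F_\omega)$ to each $\mu_\omega$. We do not need this choice to be measurable. For $\theta\in\overline\Gamma$, let $\nu_\omega^\theta$ be the law of the process $F_\omega(a+\theta n,\varphi(n),U_n)$.

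By Theorem~\ref{limit}, the measure $\nu^I_\omega$ depends measurably on $\omega$. For continuous $\Theta$,
\[
\int\Theta\,d\mu=\Lim\int\Theta(x\circ A)\,d\mu=\iint\Theta\,d\nu_\omega^I\,d\omega.
\]
For $\gamma\in\Gamma$, the measure $\nu_\omega^\gamma$ is the image of $\nu^I_\omega$ under $x\mapsto x\circ\gamma$. So it is measurable in $\omega$, and
\begin{equation}\label{e:mix}
\mu=\int\nu_\omega^\theta\,d\omega
\end{equation}
holds for all $\theta\in\Gamma$.

The map $\theta\mapsto\nu_\omega^\theta$ is weak$^*$ continuous. Indeed, the integral of $\prod_p\chi_p(x(p))$ against $\nu_\omega^\theta$ has the form $\E\prod_p\bar\chi_p(a+\theta p,\varphi(p))$, with $\bar\chi_p$ bounded and Borel, and translation in the first variable is continuous on $L^1(\hZ^d\times N_\omega)$. It follows that $\nu_\omega^\theta$ is jointly measurable, and that \eqref{e:mix} holds for all $\theta\in\overline\Gamma$.

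Integrating over $\theta$ gives $\mu=\int\bar\nu_\omega\,d\omega$, where $\bar\nu_\omega=\int_{\overline\Gamma}\nu_\omega^\theta\,d\theta$ is the law of a polynomial process. This is the last assertion of the theorem. If $\mu$ is $\Gamma$-ergodic, then it is an extreme point of the set of $\Gamma$-invariant laws, so $\mu=\bar\nu_\omega$ for almost every $\omega$.
\end{proof}

\section{Some consequences}\label{s:more}

\subsection{Additional symmetry}
Although $\SL_2(\Z)$ has many non-congruence subgroups of finite index, none of them is the symmetry group of a stationary process.

\begin{cor}\label{cong}
If $\Gamma$ is admissible, then every $\Gamma$-invariant process is $(\overline\Gamma\cap\SL_d(\Z))$-invariant. In particular, let $\Gamma$ be the group of all matrices in $\SL_2(\Z)$ that preserve a given stationary process on $\Z^2$. If $\Gamma$ contains a nontrivial unipotent element, then it is either virtually cyclic or a congruence subgroup.
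\end{cor}

\begin{proof}
For $\gamma\in\overline\Gamma\cap\SL_d(\Z)$, the substitution $n\mapsto\gamma n$ preserves the law of \eqref{e:model}. So the first statement follows from Theorem~\ref{main}. For the second, suppose $\Gamma$ is not virtually cyclic. Then it is admissible, so $\Gamma=\overline\Gamma\cap\SL_2(\Z)$. By strong approximation \cite{We}, the closure in $\SL_2(\hZ)$ of a Zariski dense subgroup of $\SL_2(\Z)$ is open. Hence $\Gamma$ contains a principal congruence subgroup.
\end{proof}

\subsection{Processes that are ergodic under translations}
Let $\ck$ be the $\sigma$-algebra generated by the sets that are invariant under $q\Z^d$ for some $q\ge1$. A stationary process is \emph{totally ergodic} if $\ck$ is trivial. We show that ergodicity of the shift alone removes the nilmanifold from the classification.

\begin{thm}\label{iid}
Let $\Gamma$ be admissible, and let $\mu$ be $\Gamma$-invariant and ergodic for $T$. Then the coordinates $x(n)$ are conditionally independent given $\ck$. In particular, a totally ergodic $\Gamma$-invariant process is i.i.d.
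\end{thm}

\begin{lem}\label{norational}
Under the same hypotheses, let $f$ be bounded, with $\E(f|\ck)=0$ and $f(x\circ\gamma)=f(x)$ almost everywhere for all $\gamma\in\Gamma$. Then $\E(f|\cz)=0$.
\end{lem}

\begin{proof}
We may assume $|f|\le1$. Fix $e\ge1$ and let $P=\{0,1\}^e$. For a $d\times e$ integer matrix $h$, put
\[
C(h)=\int\prod_{p\in P}T^{hp}f\,d\mu.
\]
We claim that for every $\epsilon>0$, the function $C$ is within $\epsilon$ of a periodic function outside a set of density zero.

Since $f(T^{\gamma n}x)=f(T^n(x\circ\gamma))$, the integral is unchanged when the points $hp$ are replaced by $Ahp$, for any $A\in\Gamma\ltimes\Z^d$. Outside a set of density zero, $h$ is injective on $P$. For such $h$, Corollary~\ref{char} gives
\[
C(h)=\Lim\int\prod_{p\in P}T^{Ahp}\E(f|\cz)\,d\mu.
\]
In the notation of Lemma~\ref{model}, choose a continuous $\kappa$ with $|\kappa|\le1$ and $\|\E(f|\cz)-\kappa\circ\bff\|_1<2^{-e}\epsilon/3$. By \eqref{e:corr} and Proposition~\ref{lines}, for $h$ outside a set of density zero, $C(h)$ is within $2\epsilon/3$ of
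\[
\E\prod_{p\in P}\kappa\bigl(\Psi(a+hp,\varphi(p))\bigr),
\]
where $\varphi$ is the Haar polynomial on $\Z^e$. This expression extends to a continuous function of $h\in\hZ^{d\times e}$, so it is a uniform limit of periodic functions. The claim follows.

We now show by induction on $e$ that $\|f\|_{q\Z^d;e}=0$ for all $q$. For $e=1$ this is the hypothesis $\E(f|\ck)=0$. Suppose it holds for $e$. By the Gowers--Cauchy--Schwarz inequality, $C$ has mean zero on every coset of $q\Z^{d\times e}$. So $\Mean CC'=0$ for every periodic $C'$, and the claim gives $\Mean C^2=0$. Since $T$ is ergodic, $\Mean C^2=\|f\|_{\Z^d;e+1}^{2^{e+1}}$. By \eqref{e:index} we get $\|f\|_{q\Z^d;e+1}=0$ for all $q$. Thus $\E(f|\cz^e_{\Z^d})=0$ for every $e$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{iid}}]
Let $f_p(x)=\chi_p(x(0))$ for $p$ in a finite set $P$, with $\chi_p$ continuous. The maps $x\mapsto x\circ\gamma$ preserve $\ck$, so Lemma~\ref{norational} applies to $f_p-\E(f_p|\ck)$. Since $\ck\subseteq\cz$ by \eqref{e:index}, it gives $\E(f_p|\cz)=\E(f_p|\ck)$.

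The ergodic action $T$ has only finitely many $q\Z^d$-invariant sets modulo null sets, and $\Gamma\ltimes\Z^d$ permutes them. Let $\phi$ be the indicator function of one of these sets. It is fixed by a finite index subgroup $\Gamma'\subseteq\Gamma$, which is again admissible. Form $\Lim$ using $\Gamma'$. We may assume $0\in P$. The functions $\phi$ and $f_p$ are $\Gamma'$-invariant and $\phi$ is $\ck$-measurable, so Corollary~\ref{char} gives
\[
\int\phi\prod_pT^pf_p\,d\mu=\Lim\int T^{A0}\phi\prod_pT^{Ap}f_p\,d\mu=\Lim\int T^{A0}\phi\prod_pT^{Ap}\E(f_p|\ck)\,d\mu.
\]
Since $A_{i,j,r}p\equiv p\pmod{j!}$, the last limit equals $\int\phi\prod_pT^p\E(f_p|\ck)\,d\mu$. The functions $\phi$ span a dense subspace of $L^2(\ck)$. Hence $\E(\prod_pT^pf_p|\ck)=\prod_p\E(T^pf_p|\ck)$, as required.
\end{proof}

\subsection{Point processes in $\R^d$}

\begin{cor}\label{pp}
Let $d\ge2$, and let $\Xi$ be an ergodic $\ASL_d(\R)$-invariant simple point process in $\R^d$. Suppose that almost every sample of $\Xi$ is nonempty and is contained in a translate of some lattice. Then $\Xi$ has the law of $t\cdot B(E)$. Here $t>0$ is a constant, $B$ is uniform in a fundamental domain for $\ASL_d(\R)/\ASL_d(\Z)$, and $E\subseteq\Z^d$ is an independent polynomial process for $\SL_d(\Z)$.
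\end{cor}

\begin{proof}
A nonempty stationary point process almost surely does not lie in a hyperplane. So the smallest coset of a subgroup of $\R^d$ that contains $\Xi$ is an affine lattice of full rank. Its covolume is constant by ergodicity, and after scaling we may take it to be $1$. This gives an equivariant map to $\ASL_d(\R)/\ASL_d(\Z)$. An action with this factor is induced from an action of $\ASL_d(\Z)$ on the fiber over $\Z^d$, and the fiber action is ergodic (see \cite{Zim}). The fiber consists of subsets of $\Z^d$, so Theorem~\ref{main} applies.
\end{proof}

\section{Further questions}

The transvection is what supplies straight lines in $\Gamma$, and we do not know whether Theorem~\ref{main} holds without it. The first case to consider is a Zariski dense subgroup of $\SL_2(\Z)$ with no unipotent elements. The measure rigidity theorems of \cite{BFLM} and \cite{BQ} determine the two point correlations for such a group. What is missing is a substitute for Corollary~\ref{char}. We do not even know whether a weak mixing process that is invariant under such a group must be i.i.d.

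Theorem~\ref{limit} uses averages designed for its proof. It would be interesting to know whether the averages of an ergodic stationary process over norm balls in $\SL_2(\Z)$ also converge to a polynomial process.

Finally, Corollary~\ref{pp} treats only point processes that lie in lattices. The classification of all $\ASL_d(\R)$-invariant point processes, on which there is a conjecture in \cite{FM}, is not addressed by our method. A point process has to be smoothed before ergodic theorems can be applied to it, and a transvection shears the smoothing function as well as the pattern.

\end{document}
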